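\documentclass[10pt]{amsart}

\usepackage{amssymb}
\usepackage{hyperref}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{\bf Example}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\aaa}{\mathfrak{a}}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}

\title{The Poisson boundary of random lattices in symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

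\begin{document}

\subjclass[2020]{60J50, 60K37, 60D05, 22E40.}

\begin{abstract}
We identify the Poisson boundary of invariant random graphs in symmetric spaces of noncompact type, in every rank. It is the Furstenberg boundary $G/P$ as soon as $\deg \cdot \log\log\deg$ is integrable, with no condition on the lengths of the edges. This solves the identification problem for Poisson--Delaunay graphs in higher rank. The same conclusion holds for every distributional lattice in rank one, and for every infinite cluster of Bernoulli percolation on a Zariski dense discrete subgroup. The main step is a localization theorem, which recovers the position of the walk from the way the harmonic measure decays around its limit point.
\end{abstract}

\maketitle

\section{Introduction}

The bounded harmonic functions of a Markov chain are parametrized by a measure space, its \emph{Poisson boundary}. When the chain moves in a geometric space, the \emph{identification problem} asks whether this measure space is a natural boundary of that space. For a symmetric space $X = G/K$ of noncompact type, the model answer is due to Furstenberg \cite{Fu}: the boundary is the flag manifold $\FF := G/P$, where $P$ is a minimal parabolic subgroup. The same answer holds for random walks of finite entropy on lattices of $G$ \cite{Le, K85, K00, CFFT}.

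A lattice is only one way to discretize $X$. One can also take a random discrete set with isometry invariant law, such as a Poisson process, and join two points when their Voronoi cells meet. Benjamini--Paquette--Pfeffer \cite{BPP} studied the resulting \emph{Delaunay graph} in the hyperbolic plane. Paquette \cite{Pa} considered arbitrary symmetric spaces, introduced the name \emph{distributional lattice} for such processes with finite mean degree, and proved that simple random walk on them escapes at positive speed in $X$.

To our knowledge, the identification problem for these graphs has remained open in rank at least two, even for the Poisson process. We solve it in every rank under a weak condition on the degrees, and in rank one for all distributional lattices.

Let us fix the setting. The group $G$ is the identity component of the real points of a connected semisimple algebraic group, and has no compact factors. We write $d$ for the invariant metric of $X$, $o$ for the point fixed by $K$, and $r$ for the rank. Representations of $G$ are real, finite dimensional and algebraic.

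A \emph{network} $\omega = (V, c)$ consists of a locally finite set $V \subset G$ and weights $c(x,y) \geq 0$ such that
$$0 < m(x) := \sum_{y \in V} c(x,y) = \sum_{y \in V} c(y,x) < \infty$$
and the kernel $p(x,y) := c(x,y)/m(x)$ is irreducible. The group $G$ acts on networks on the left. Let $\Omega$ be the space of networks with $e \in V$.

\begin{definition} \label{D:network}
A \emph{unimodular network} is a probability measure $\QQ$ on $\Omega$ such that $\int m(e) \, d\QQ < \infty$ and, for every Borel $f \geq 0$,
\begin{equation} \label{E:mtp}
\int \sum_{x \in V} f(\omega, x) \, d\QQ = \int \sum_{x \in V} f(x^{-1}\omega, x^{-1}) \, d\QQ.
\end{equation}
It is \emph{Zariski dense} if, whenever $L(\omega)$ is a measurably varying subspace of a representation of $G$ with $L(x^{-1}\omega) = x^{-1} L(\omega)$ for a.e. $\omega$ and all $x \in V$, the subspace $L(\omega)$ is almost surely $G$-invariant.
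\end{definition}

We sample $\omega$ from $\QQ$ biased by $m(e)$. Starting at $x_0 = e$, we then run the chain $(x_n)_{n \geq 0}$ with kernel $p$ and, independently, the chain $(x_{-n})_{n \geq 0}$ with kernel $\check p(x,y) := c(y,x)/m(x)$. The joint law is denoted by $\PP$.

\subsection{Localization}

We will show that, in a Zariski dense network, $x_n$ and $x_{-n}$ converge along a set of times of density one to flags $\xi$ and $\eta$ in $\FF$ (Corollary \ref{C:flags}). Our main estimate says that these two flags leave only polynomially many likely positions for the walk.

\begin{theorem}[Localization] \label{T:local}
Let $\QQ$ be a Zariski dense unimodular network. For every $\epsilon > 0$ there are a constant $C$ and sets $A_t = A_t(\omega, \xi, \eta) \subset V$, $t \geq 1$, with $|A_t| \leq C t^r$, such that for all $n \geq 1$ and $t \geq 1$
$$\PP\Big( x_n \notin A_t \ \textup{ and } \ \min\big\{ d(o, x_n o), \, -\log p^n(e, x_n) \big\} \leq t \Big) \leq \epsilon.$$
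\end{theorem}

With the first term of the minimum, this is the familiar fact that a flat has polynomial growth. The content lies in the second term, which does not involve distances: a vertex reached with probability $e^{-t}$ may be arbitrarily far from $o$.

The idea is as follows. Given $x_n$, the flag $\xi$ is still random at a scale dictated by the singular values of $x_n$. Because of this, the harmonic measure of a ball centered at $\xi$ usually drops by a factor $2$ as the radius crosses that scale. Only $O(t)$ such drops can occur before the measure falls below $e^{-t}$. Hence each of the $r$ Cartan coordinates of $x_n$ is close to one of $O(t)$ numbers which can be read off from $\omega$ and $\xi$.

\subsection{Identification of the boundary}

Let $\nu_x$ be the law of $\xi$ for the walk in $\omega$ started at $x$. We say that \emph{$\FF$ is the Poisson boundary of $\omega$} if $f \mapsto (x \mapsto \int f \, d\nu_x)$ is a bijection from $L^\infty(\FF, \nu_e)$ onto the bounded $p$-harmonic functions on $V$.

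\begin{theorem}[Poisson boundary of unimodular networks] \label{T:main}
Let $\QQ$ be a Zariski dense unimodular network. Suppose that
$$\EE \log\Big(1 + \log \frac{1}{p(e, x_1)}\Big) < \infty \qquad \textup{or} \qquad \EE \log\big(1 + d(o, x_1 o)\big) < \infty.$$
Then $\FF$ is the Poisson boundary of almost every $\omega$.
\end{theorem}

The first condition is weaker than finite entropy. Some hypothesis is needed, since Chawla--Frisch \cite{CF} have constructed random walks on free groups whose Poisson boundary is larger than the geometric one.

\subsection{Applications}

In the next two statements $G$ is the identity component of the isometry group of $X$. An \emph{invariant random graph} is a random connected graph with $G$-invariant law, whose vertex set is a nonempty point process of finite intensity in $X$. We write $\EE_o$ for the Palm expectation.

\begin{theorem}[Invariant random graphs] \label{T:graphs}
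Consider an invariant random graph in a symmetric space $X$ of noncompact type. Assume one of the following:
\begin{enumerate}
\item $\EE_o \big[ \deg(o) \log\log(\deg(o) + 3) \big] < \infty$;
\item $\EE_o \sum_{y \sim o} \log(2 + d(o,y)) < \infty$;
\item $X$ has rank one, the graph is the Delaunay graph of its vertex set, and $\EE_o \deg(o) < \infty$.
\end{enumerate}
Then almost surely $\FF$ is the Poisson boundary of simple random walk on the graph.
\end{theorem}

Case (3) contains every distributional lattice in rank one. In higher rank we do not know whether finite mean degree alone is enough. For the Poisson process we obtain a more precise picture.

\begin{theorem}[Poisson--Delaunay graphs] \label{T:PD}
For every symmetric space $X$ of noncompact type and every intensity, there is a vector $\Lambda$ in the open Weyl chamber with the following property. Almost surely, simple random walk on the Poisson--Delaunay graph stays at distance $o(n)$ from a ray $n \mapsto g \exp(n\Lambda) o$, for some random $g \in G$. In particular it converges to a regular point of the visual boundary. The $G$-orbit of this point is a copy of $\FF$, and with the hitting measure it is the Poisson boundary.
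\end{theorem}

Theorem \ref{T:main} also applies to percolation, including the phase with infinitely many infinite clusters. An example is any Cayley graph of $SL_d(\mathbb{Z})$.

\begin{theorem}[Percolation clusters] \label{T:perc}
Let $\Gamma < G$ be a finitely generated, discrete, Zariski dense subgroup. For Bernoulli bond percolation with parameter above $p_c$ on any Cayley graph of $\Gamma$, almost surely $\FF$ is the Poisson boundary of every infinite cluster.
\end{theorem}

\subsection{Historical remarks}

For discrete subgroups of $G$, the identification is due to Ledrappier \cite{Le} and Kaimanovich \cite{K85} under a first moment condition, and to Kaimanovich \cite{K00} under finite entropy and finite logarithmic moment. The closest earlier result is that of Chawla--Forghani--Frisch--Tiozzo \cite{CFFT}, who assume only finite entropy. Their setting is the deterministic case $V = \Gamma$, $c(x,y) = \mu(x^{-1}y)$ of Theorem \ref{T:main}. Like \cite{K00} and \cite{CFFT}, we use the flat spanned by $\xi$ and $\eta$. The proof in \cite{CFFT} locates the walk on this flat by revealing its long increments, which is affordable when the increments have finite entropy. In a random graph the increments can have infinite entropy even when the degrees have all moments (Example \ref{X:long}), and Theorem \ref{T:local} replaces this step.

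Entropy theory for stationary random graphs and equivalence relations is developed in \cite{BC, KS}, and unimodular planar triangulations are treated in \cite{AHNR}. For hyperbolic Poisson--Delaunay graphs, see \cite{BPP} and the recent singularity theorem of Sakamoto \cite{Sa}. Our entropy criterion is a variant of Kaimanovich's \cite{K00}. Its proof combines trapping sets with the ergodic theorem for a Radon--Nikodym cocycle of possibly infinite mean, as Forghani--Tiozzo \cite{FT} do for locally compact groups.

For independent increments, boundary maps and regularity of the drift go back to Guivarc'h--Raugi \cite{GR} and Gol'dsheid--Margulis \cite{GM}. Bader--Furman \cite{BF, BF2} extended them to Zariski dense cocycles, and transverse boundary maps for measured groupoids are constructed in \cite{Gpd}. Section \ref{S:map} and Proposition \ref{P:drift} are versions of these results, which we prove in the form that we need. For the Poisson--Delaunay graph alone, they could be combined with the classical strip method. Cases (1) and (3) of Theorem \ref{T:graphs} are outside the scope of that method.

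\section{Harmonic families and Furstenberg entropy} \label{S:entropy}

In this section $\QQ$ is any unimodular network. By \eqref{E:mtp}, a property that holds for almost every $\omega$ holds almost surely for all the networks $x^{-1}\omega$, $x \in V$, at once. Put $\omega_n := x_n^{-1}\omega$, and define the shift
$$T(\omega, (x_n)_{n \in \mathbb{Z}}) := (x_1^{-1}\omega, (x_1^{-1} x_{n+1})_{n \in \mathbb{Z}}).$$
We call $(x_n)_{n \leq 0}$ the \emph{past}, and write $\PP^\omega$ for the conditional law given $\omega$. The following standard lemma (compare \cite{AL}) is proved in the Appendix.

\begin{lemma} \label{L:shift}
The map $T$ is invertible and preserves $\PP$. Every $T$-invariant function agrees almost surely with a function of $\omega$.
\end{lemma}

\subsection{Harmonic families}

Let $B$ be a compact metrizable $G$-space. A \emph{harmonic family} on $B$ is a Borel map $\nu : \Omega \to \Prob(B)$ such that the measures $\nu_x := x\,\nu(x^{-1}\omega)$ almost surely satisfy $\nu_x = \sum_y p(x,y) \nu_y$. Iterating gives
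\begin{equation} \label{E:harnack}
\nu_x \geq p^n(x,y)\, \nu_y,
\end{equation}
so all the $\nu_x$ are equivalent. Harmonic families always exist; see the Appendix. By martingale convergence, the weak limit
$$\theta := \lim_{n \to \infty} \nu_{x_n} = \lim_{n \to \infty} x_n \nu(\omega_n)$$
exists almost surely. It satisfies $\theta \circ T^n = x_n^{-1}\theta$ for $n \in \mathbb{Z}$, and its conditional mean given $\omega$ and $(x_i)_{i \leq n}$ is $\nu_{x_n}$ for $n \geq 0$. If $\theta = \delta_\xi$ is almost surely a point mass, we call $(B, \nu)$ a \emph{boundary}. In that case $\nu_{x_n}$ is the conditional law of $\xi$.

\subsection{An entropy criterion}

The next criterion does not assume finite entropy.

\begin{proposition}[Entropy criterion] \label{P:criterion}
Let $(B, \nu)$ be a boundary. Suppose that for all $\epsilon, \delta > 0$ there are sets $A_n \subset V$, determined by $\omega$, $\xi$ and the past, such that for all large $n$
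$$|A_n| \leq e^{\delta n} \qquad \textup{and} \qquad \PP(x_n \in A_n) \geq 1 - \epsilon.$$
Then $B$ is the Poisson boundary of almost every $\omega$.
\end{proposition}

\begin{proof}
For fixed $\omega$, let $\mathcal{T}$ be the tail $\sigma$-algebra of $(x_n)_{n \geq 0}$. The point $\xi$ is $\mathcal{T}$-measurable. Let $\gamma = (x_0, \dots, x_k)$ be the observed initial segment, and let $p(\gamma)$ be its probability. By the Markov property and the backward martingale theorem,
$$\PP^\omega(\gamma \mid \mathcal{T}) = p(\gamma) M_k, \qquad \PP^\omega(\gamma \mid \xi) = p(\gamma) M'_k,$$
where
$$M_k := \lim_{j \to \infty} \frac{p^{j-k}(x_k, x_j)}{p^j(e, x_j)}, \qquad M'_k := \frac{d\nu_{x_k}}{d\nu_e}(\xi).$$
Both $M_k$ and $M'_k$ are almost surely positive, and both are multiplicative cocycles over $T$. Thus
$$S_k := \log \frac{M_k}{M'_k} = \sum_{i=0}^{k-1} u \circ T^i, \qquad u := \log \frac{M_1}{M'_1}.$$
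The mean of $u$ is the Furstenberg entropy of the Poisson boundary relative to $B$. Conditioning on $\mathcal{T}$ gives $\EE^\omega[e^{-u} \mid \mathcal{T}] \leq \sum_y \PP^\omega(x_1 = y \mid \xi) = 1$. So the negative part of $u$ is integrable, and
\begin{equation} \label{E:positive}
\EE u \geq \EE[e^{-u} - 1 + u] \geq 0.
\end{equation}
By Birkhoff's theorem, $S_n/n$ converges almost surely to a limit $\bar u \in (-\infty, +\infty]$ with $\EE \bar u = \EE u$.

Let $q_n(x) := p^n(e,x) \frac{d\nu_x}{d\nu_e}(\xi)$. This is the conditional law of $x_n$ given $\omega$, $\xi$ and the past, because the past is independent of the future given $\omega$. Since $p^n(e, x_n) M_n \leq 1$, we have $S_n \leq -\log q_n(x_n)$. Moreover, for large $n$,
$$\PP\big(x_n \in A_n, \ q_n(x_n) \leq e^{-2\delta n}\big) \leq e^{\delta n} e^{-2\delta n}.$$
Therefore $\PP(S_n \leq 2\delta n) \geq 1 - \epsilon - e^{-\delta n}$, and so $\PP(\bar u \leq 2\delta) \geq 1 - \epsilon$. As $\epsilon$ and $\delta$ are arbitrary, $\EE u \leq 0$. Now \eqref{E:positive} forces $u = 0$, whence $M_k = M'_k$ almost surely for all $k$.

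For a typical $\omega$ and a fixed finite path $\gamma$, this says that $\PP^\omega(\gamma \mid \mathcal{T})$ equals $\PP^\omega(\gamma \mid \xi)$ wherever it is nonzero. The two functions have the same mean, so they are equal. Hence a bounded $\mathcal{T}$-measurable function $\Phi$ has the same integral as $\EE^\omega[\Phi \mid \xi]$ over every cylinder, and is therefore a function of $\xi$.

If $h$ is bounded and harmonic, it follows that $\lim h(x_n) = f(\xi)$ for some bounded $f$, and then $h(x) = \int f \, d\nu_x$ for all $x \in V$. The function $f$ is unique because $\int f \, d\nu_{x_n} \to f(\xi)$ almost surely.
\end{proof}

\section{The boundary map} \label{S:map}

We now construct $\xi$ and $\eta$. From here until the end of Section \ref{S:ident}, $\QQ$ is Zariski dense.

\subsection{Flags and representations}

We recall some standard facts; see \cite[Chapters 6, 8, 10]{BQ} and \cite[Section 2]{CFFT}. Let $P = MAN$, let $\aaa$ be the Lie algebra of $A$, and let $\Pi$ be the set of simple roots, which is a basis of $\aaa^*$. Let $\mathcal{W}$ be the Weyl group and $w_0$ its longest element. The Cartan projection $\kappa$ is defined by $g \in K \exp(\kappa(g)) K$ with $\kappa(g)$ dominant. It satisfies $\|\kappa(g)\| = d(o, go)$ and
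\begin{equation} \label{E:lip}
\|\kappa(g^{-1}h) - \kappa(g'^{-1}h')\| \leq d(go, g'o) + d(ho, h'o).
\end{equation}

For each $\alpha \in \Pi$ there is an irreducible representation $W_\alpha$, with a $K$-invariant Euclidean structure for which $A$ is symmetric, with the following properties. The highest weight $\chi_\alpha$ has a one-dimensional weight space $\RR v_\alpha$, the form $\chi_\alpha - \alpha$ is a weight, and the two largest singular values of $g \in G$ on $W_\alpha$ satisfy
\begin{equation} \label{E:gap}
s_2(g)/s_1(g) = e^{-\alpha(\kappa(g))}.
\end{equation}
The equivariant maps $\iota_\alpha : \FF \to \Proj(W_\alpha)$, $gP \mapsto \RR g v_\alpha$, together separate points. The highest weight line of the dual gives in the same way $\iota^*_\alpha : \FF \to \Proj(W_\alpha^*)$.

Two flags $\xi, \eta$ are \emph{transverse} if $(\xi, \eta) = g(P, w_0 P)$ for some $g \in G$. Equivalently, $\iota_\alpha^*(\eta)$ does not vanish on $\iota_\alpha(\xi)$ for any $\alpha$. The element $g$ is unique up to right multiplication by $MA$, so the flat $F(\xi, \eta) := gAo$ is well defined.

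A sequence $(g_n)$ in $G$ \emph{converges to} $\xi \in \FF$ if, for each $\alpha$, every limit point of $g_n/\|g_n\|$ in $\End(W_\alpha)$ has image $\iota_\alpha(\xi)$. This is the usual notion of convergence to the Furstenberg boundary, and it depends only on the points $g_n o$.

\subsection{Proper measures}

A probability measure on $\Proj(W)$ is \emph{proper} if it gives zero mass to every proper projective subspace. Fix a harmonic family $\nu$ on $\FF$.

\begin{lemma} \label{L:proper}
Let $W$ be irreducible and let $\iota : \FF \to \Proj(W)$ be equivariant. Then $\iota_*\nu_e$ is almost surely proper.
\end{lemma}

\begin{proof}
Put $\lambda_x := \iota_*\nu_x$. Let $k$ be the least dimension of a subspace $L$ with $\lambda_x(\Proj(L)) > 0$; by \eqref{E:harnack} it does not depend on $x$. Distinct $k$-dimensional subspaces meet in a null set. So the largest $\lambda_x$-mass $b(x)$ of such a subspace is attained, on a finite set $\mathcal{L}(x)$ of subspaces.

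We have $b(x) \leq \sum_y p(x,y) b(y)$, while $\EE\, b(x_1) = \EE\, b(e)$ by stationarity. Hence equality holds at $e$, and so at every vertex. This forces $\mathcal{L}(x) \subset \mathcal{L}(y)$ whenever $p(x,y) > 0$. By irreducibility of $p$, the set $\mathcal{L}(x)$ does not depend on $x$.

For each $j$, the homogeneous polynomials of degree $j$ vanishing on $\bigcup \mathcal{L}(e)$ therefore form an equivariant subspace of $\Sym^j W^*$. By Zariski density it is $G$-invariant, and thus so is $\bigcup \mathcal{L}(e)$. As $G$ is connected, it preserves each member of $\mathcal{L}(e)$. Since $W$ is irreducible, $k = \dim W$.
\end{proof}

The past is the walk on the network with transposed weights, which is again unimodular and Zariski dense. Fix a harmonic family $\check\nu$ on $\FF$ for it, and put $\check\theta := \lim \check\nu_{x_{-n}}$. By Lemma \ref{L:proper} and inner regularity, there are increasing compact sets $\KK_j \subset \Prob(\FF)$ such that:
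\begin{itemize}
\item every element of $\KK_j$ has proper image under each $\iota_\alpha$ and each $\iota_\alpha^*$;
\item almost surely, $\nu(\omega)$ and $\check\nu(\omega)$ lie in $\bigcup_j \KK_j$.
\end{itemize}

\begin{lemma} \label{L:limits}
Fix $\alpha$, and let $L \subset W_\alpha$ be the span of the support of $(\iota_\alpha)_*\theta$. Almost surely, $(\iota_\alpha)_*\theta$ is a proper measure on $\Proj(L)$. Moreover, for each $j$, every limit point of $x_n/\|x_n\|$ in $\End(W_\alpha)$ along the times $n \geq 0$ with $\nu(\omega_n) \in \KK_j$ has image $L$. The analogous statements hold for $\check\theta$, $\check\nu$ and $x_{-n}$, and for $W_\alpha^*$.
\end{lemma}

\begin{proof}
Consider a sequence of such times along which $x_n/\|x_n\| \to \pi$. After passing to a subsequence, $(\iota_\alpha)_*\nu(\omega_n)$ tends to a proper measure $\lambda$. The projective maps $x_n$ converge to $\pi$ locally uniformly outside $\Proj(\ker \pi)$, which is $\lambda$-null. Hence $(\iota_\alpha)_*\theta = \pi_*\lambda$, and this is a proper measure on $\Proj(\operatorname{im} \pi)$. By Poincar\'e recurrence, such a sequence of times exists for some $j$.
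\end{proof}

\subsection{Proximality}

We will use the following theorem \cite{Ty, AMR}. For a proper measure $\lambda$ on $\Proj(L)$ there is a Euclidean structure on $L$, unique up to scale, for which $\int v \otimes v \, \|v\|^{-2} \, d\lambda$ is a multiple of the identity. By uniqueness, it depends on $\lambda$ in a Borel and equivariant way.

\begin{proposition} \label{P:dirac}
The measures $\theta$ and $\check\theta$ are almost surely point masses.
\end{proposition}

\begin{proof}
By symmetry it is enough to treat $\theta$. Fix $\alpha$, write $W = W_\alpha$, and let $L$ be as in Lemma \ref{L:limits}. We must show that $\dim L = 1$.

Let $(f_i)$ be an orthonormal basis of $L$ for the Euclidean structure attached to $(\iota_\alpha)_*\theta$. Put $s := \sum_i f_i \otimes f_i \in \Sym^2 W$, which is defined up to a positive scalar. In the same way, $(\iota_\alpha^*)_*\check\theta$ gives a nonzero subspace $\check L \subset W^*$ and a tensor $\check s \in \Sym^2 W^*$. The latter is a nonnegative quadratic form on $W$ with kernel $\check L^\perp$.

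\emph{Step 1: almost surely $L \cap \check L^\perp = 0$.} Put $h_n := x_{-n}^{-1}$. It maps $L$ conformally onto $L \circ T^{-n}$, for the two attached structures. Let $E_j$ be the event that $\check\nu(\omega) \in \KK_j$ and that the attached structure on $L$ is, up to scale, $j$-bi-Lipschitz to the one induced by $W$. Almost every path lies in some $E_j$, and returns to it infinitely often under $T^{-1}$. Along these returns the restriction of $h_n$ to $L$ has bounded distortion. So a limit point $\pi$ of $h_n/\|h_n\|$ along them is either injective or zero on $L$.

The element $x_{-n}$ acts on $W^*$ by the transpose of $h_n$. Hence $\ker \pi = \check L^\perp$ by Lemma \ref{L:limits}, and $L \cap \check L^\perp$ is $0$ or $L$. But given $\omega$ and the past, the mean of $(\iota_\alpha)_*\theta(\Proj(\check L^\perp))$ is $(\iota_\alpha)_*\nu_e(\Proj(\check L^\perp)) = 0$. This excludes the second case.

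\emph{Step 2: an invariant.} View $s$ as a map $W^* \to W$ and $\check s$ as a map $W \to W^*$. By Step 1, the endomorphism $s\check s$ has $\dim L$ positive eigenvalues, and its other eigenvalues vanish. Thus
$$J := \frac{\tr\big((s\check s)^2\big)}{(\tr s\check s)^2}$$
equals $1$ if and only if $\dim L = 1$. The shift changes $s \check s$ by a conjugation and a scalar. By Lemma \ref{L:shift}, $J = J(\omega)$ is therefore a function of $\omega$.

\emph{Step 3: $J = 1$.} Let $I(\omega)$ be the space of quadratic forms on $\Sym^2 W$ which vanish at $s$ almost surely under $\PP^\omega$. The laws of $\theta$ for different starting vertices are equivalent, so $I(\omega)$ is equivariant. By Zariski density it is $G$-invariant. The past and the future are independent given $\omega$, so by Fubini's theorem the form
$$\Psi(s') := \tr\big((s'\check s)^2\big) - J(\omega) (\tr s'\check s)^2$$
almost surely belongs to $I(\omega)$. Since $I(\omega)$ is finite dimensional and $G$-invariant, almost surely $\Psi(g \cdot s) = 0$ for all $g \in G$.

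Take $a = \exp(b)$ with $b$ in the open Weyl chamber. Then $a^n/\|a^n\|$ tends to the orthogonal projection $\pi_0$ onto $\RR v_\alpha$. By irreducibility, there are $g_1, g_2 \in G$ such that $\pi_0 g_2 L \neq 0$ and $v := g_1 v_\alpha \notin \check L^\perp$. The tensors $\|a^n\|^{-2} (g_1 a^n g_2) \cdot s$ converge to a positive multiple of $v \otimes v$. Hence $0 = \Psi(v \otimes v) = (1 - J)\, \check s(v,v)^2$, and $J = 1$.
\end{proof}

\begin{corollary} \label{C:flags}
Write $\theta = \delta_\xi$ and $\check\theta = \delta_\eta$. Almost surely, $\xi$ and $\eta$ are transverse, and for every $j$ the walk $x_n$ converges to $\xi$ along the times with $\nu(\omega_n) \in \KK_j$. In particular $x_n \to \xi$ along a set of times of density one, and likewise $x_{-n} \to \eta$.
\end{corollary}

\begin{proof}
Given $\omega$ and $\eta$, the law of $\xi$ is $\nu_e$, so transversality follows from Lemma \ref{L:proper}. Convergence follows from Lemma \ref{L:limits}. By Birkhoff's theorem the increasing sets $\{n : \nu(\omega_n) \in \KK_j\}$ have densities tending to $1$. Removing a long enough initial segment from each of them and taking the union gives the last claim.
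\end{proof}

\section{The localization theorem} \label{S:local}

We now prove Theorem \ref{T:local}, beginning with a deterministic lemma.

\subsection{Detecting the scale}

Let $W$ be a Euclidean space of dimension at least $2$. We give $\Proj(W)$ the metric $\|v \wedge v'\|/(\|v\| \|v'\|)$, and write $B(z, \rho)$ for closed balls. For a probability measure $\sigma$ on $\Proj(W)$ and an integer $j \geq 0$, put
$$\rho_j(\sigma, z) := \inf\{ \rho > 0 : \sigma(B(z, \rho)) \geq 2^{-j} \}.$$

\begin{lemma}[Scale detection] \label{L:scale}
Let $\epsilon, \delta \in (0, 1/2)$, and let $\lambda$ be a probability measure on $\Proj(W)$ such that
\begin{equation} \label{E:spread}
\lambda\{ \RR v : |\langle v, w \rangle| \leq \delta \|v\| \|w\| \} \leq \epsilon \qquad \textup{for all } w \neq 0.
\end{equation}
Let $g \in GL(W)$ and $\tau := s_2(g)/s_1(g)$. Let $\sigma$ be a probability measure with $\sigma \geq a \, g_*\lambda$, where $a > 0$. Then for all $u \in \Proj(W)$ outside a set of $\lambda$-measure at most $2\epsilon$, there is an integer $j$ with
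$$0 \leq j \leq 2 + \log_2(1/a) \qquad \textup{and} \qquad \delta^2\tau/2 \leq \rho_j(\sigma, gu) \leq 2\tau/\delta^2.$$
\end{lemma}

\begin{proof}
Choose an orthonormal basis $(e_i)$ such that the $ge_i$ are orthogonal, of lengths $s_i(g)$. Let $U$ be the set of lines spanned by unit vectors $v$ with $|v_1| > \delta$. Then $\lambda(U) \geq 1 - \epsilon$. For $u = \RR v$ and $u' = \RR v'$ in $U$, with $v, v'$ unit vectors, we have
$$s_1 s_2 |v_1 v'_2 - v_2 v'_1| \leq \|gv \wedge gv'\| \leq s_1 s_2 \qquad \textup{and} \qquad \delta s_1 \leq \|gv\|, \|gv'\| \leq s_1.$$
Hence
\begin{equation} \label{E:twosided}
\tau \, |v_1 v'_2 - v_2 v'_1| \leq \operatorname{dist}(gu, gu') \leq \tau/\delta^2.
\end{equation}
The vector $w = (-v_2, v_1, 0, \dots, 0)$ has norm greater than $\delta$. So \eqref{E:spread} gives, for each $u \in U$,
\begin{equation} \label{E:close}
\lambda\{ u' \in U : \operatorname{dist}(gu, gu') \leq \delta^2 \tau \} \leq \epsilon.
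\end{equation}

Put $\rho^- := \delta^2\tau/2$ and $\rho^+ := 2\tau/\delta^2$. By \eqref{E:twosided}, $B(gu', \rho^-) \subset B(gu, \rho^+)$ for all $u, u' \in U$. Consider
$$U' := \big\{ u \in U : \sigma(B(gu, \rho^-)) > \tfrac12 \sigma(B(gu, \rho^+)) \big\}.$$
If $u, u' \in U'$, the balls $B(gu, \rho^-)$ and $B(gu', \rho^-)$ must meet. Otherwise both would lie disjointly in $B(gu, \rho^+)$ and in $B(gu', \rho^+)$, and each would have larger mass than the other. Thus $\lambda(U') \leq \epsilon$ by \eqref{E:close}.

Now let $u \in U \setminus U'$ and $b := \sigma(B(gu, \rho^+))$. This ball contains $gU$, so $b \geq a/2$. The integer $j := \lceil \log_2(1/b) \rceil$ lies in the stated range, and
$$\sigma(B(gu, \rho^-)) \leq b/2 < 2^{-j} \leq b.$$
Therefore $\rho^- \leq \rho_j(\sigma, gu) \leq \rho^+$.
\end{proof}

\subsection{From scales to vertices}

Let $F := F(\xi, \eta)$ and $D := d(o, F)$. Since $F \circ T^n = x_n^{-1}F$, we have
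\begin{equation} \label{E:D}
d(x_n o, F) = D \circ T^n.
\end{equation}
Choose $g_0 = g_0(\xi, \eta) \in G$ measurably, so that $(\xi, \eta) = g_0(P, w_0P)$ and $g_0 o$ is the point of $F$ nearest to $o$. The map $b \mapsto g_0 \exp(b) o$ is an isometry from $\aaa$ onto $F$.

\begin{lemma} \label{L:crowd}
Given $\epsilon, R > 0$, there is a constant $N$ with the following property. To every finite set $Z \subset X$ one can associate measurably a set $A(Z) \subset V$, depending only on $Z$ and $\omega$, such that $|A(Z)| \leq N|Z|$ and, for every random $Z$ and every $n$,
$$\PP\big( d(x_n o, Z) \leq R, \ x_n \notin A(Z) \big) \leq \epsilon.$$
\end{lemma}

\begin{proof}
Let $N(x)$ be the number of $y \in V$ with $d(xo, yo) \leq 2R$. It is finite, and $N(x_n)$ has the law of $N(e)$. Choose $N$ with $\PP(N(e) > N) \leq \epsilon$, and let $A(Z)$ be the set of $x \in V$ with $d(xo, Z) \leq R$ and $N(x) \leq N$. A ball of radius $R$ contains $xo$ for at most $N$ such vertices.
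\end{proof}

\begin{proof}[Proof of Theorem \ref{T:local}]
We may assume $\epsilon < 1/2$. Choose $\KK = \KK_j$ with $\PP(\nu(\omega) \notin \KK) \leq \epsilon$. By compactness and properness, there is $\delta$ such that \eqref{E:spread} holds for the images of all elements of $\KK$ under all the $\iota_\alpha$.

Put $\sigma_\alpha := (\iota_\alpha)_*\nu_e$, which has no atoms. Let $\mathcal{S}_t$ be the set of $b \in \aaa$ such that, for every $\alpha \in \Pi$,
$$\alpha(b) \in \big\{ -\log \rho_j(\sigma_\alpha, \iota_\alpha(\xi)) \ : \ 0 \leq j \leq 2 + t/\log 2 \big\}.$$
This set depends only on $\omega$ and $\xi$, and it has $O(t^r)$ elements.

Condition on $\omega$ and $x_0, \dots, x_n$, and suppose that $\nu(\omega_n) \in \KK$ and $p^n(e, x_n) \geq e^{-t}$. Then $\iota_\alpha(\xi)$ has law $(x_n)_*\lambda$, where $\lambda := (\iota_\alpha)_*\nu(\omega_n)$. By \eqref{E:harnack}, $\sigma_\alpha \geq e^{-t} (x_n)_*\lambda$. Apply Lemma \ref{L:scale} with $g = x_n$ for each $\alpha$, and use \eqref{E:gap}. We find that, with conditional probability at least $1 - 2r\epsilon$,
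\begin{equation} \label{E:list}
\operatorname{dist}(\kappa(x_n), \mathcal{S}_t) \leq C_1,
\end{equation}
where $C_1 \geq 1$ depends only on $G$ and $\delta$. Enlarge $\mathcal{S}_t$ by a $1$-net of the ball of radius $t$ in $\aaa$. It still has $O(t^r)$ elements, and now \eqref{E:list} also holds whenever $d(o, x_n o) \leq t$.

Choose $R$ with $\PP(D > R) \leq \epsilon$. By \eqref{E:D}, outside an event of probability $2\epsilon$ we have $d(o, g_0 o) \leq R$ and $d(x_n o, g_0 \exp(b) o) \leq R$ for some $b \in \aaa$. Then $\|\kappa(\exp b) - \kappa(x_n)\| \leq 2R$ by \eqref{E:lip}, and $\kappa(\exp b)$ lies in the orbit $\mathcal{W} b$. If \eqref{E:list} holds as well, $x_n o$ is within $3R + C_1$ of the set
$$Z_t := \{ g_0 \exp(wb') o \ : \ w \in \mathcal{W}, \ b' \in \mathcal{S}_t \}.$$
Let $A_t := A(Z_t)$ be given by Lemma \ref{L:crowd} with radius $3R + C_1$. Then $|A_t| \leq Ct^r$, and the probability in the statement is at most $(2r + 4)\epsilon$.
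\end{proof}

\section{Poisson boundary and drift} \label{S:ident}

\begin{proof}[Proof of Theorem \ref{T:main}]
Let $Y$ be $-\log p(e, x_1)$ or $d(o, x_1 o)$, chosen so that $\EE \log(1 + Y) < \infty$. The minimum in Theorem \ref{T:local} is at most $\sum_{i < n} Y \circ T^i$. By the Borel--Cantelli lemma, $\log(1 + Y \circ T^i)/i \to 0$ almost surely. So for each $\delta > 0$ this sum is at most $t_n := e^{\delta n/(2r)}$ with probability tending to $1$. For large $n$, the sets $A_{t_n}$ have at most $e^{\delta n}$ elements and contain $x_n$ with probability at least $1 - 2\epsilon$. Proposition \ref{P:criterion} applies.
\end{proof}

Under a first moment condition, the walk follows a regular geodesic. The tracking argument below is that of Tiozzo \cite{Ti}.

\begin{proposition}[Regular drift] \label{P:drift}
If $\EE\, d(o, x_1 o) < \infty$, there is a $T$-invariant random vector $\Lambda$ in the open Weyl chamber such that $d(x_n o, g_0 \exp(n\Lambda) o) = o(n)$ almost surely.
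\end{proposition}

\begin{proof}
Both $g_0$ and $x_n (g_0 \circ T^n)$ send $(P, w_0P)$ to $(\xi, \eta)$. Hence
\begin{equation} \label{E:MA}
g_0^{-1} x_n (g_0 \circ T^n) = m_n \exp(b_n), \qquad m_n \in M, \ b_n \in \aaa,
\end{equation}
and $(b_n)$ is an additive cocycle. The point $g_0 \exp(b_n) o$ is the projection of $x_n o$ to $F$. So $\|b_1\|$ and $|D \circ T - D|$ are both at most $d(o, x_1 o)$. By Birkhoff's theorem, $b_n/n$ converges to an invariant vector $\Lambda$, and $(D \circ T^n)/n$ converges as well. The latter tends to $0$ in probability, hence almost surely. This proves the tracking statement.

Let $E$ be the event that $\nu(\omega) \in \KK_j$ and $D \leq j$. Along the visits to $E$, the elements $g_0 \circ T^n$ are bounded and $x_n \to \xi$. By \eqref{E:MA}, every limit point of $\exp(b_n)/\|\exp(b_n)\|$ in $\End(W_\alpha)$ along these times has image $\RR v_\alpha$. Comparing the weights $\chi_\alpha$ and $\chi_\alpha - \alpha$ gives $\alpha(b_n) \to +\infty$ along the visits.

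By a theorem of Kesten \cite{Ke}, the partial sums of a stationary sequence grow at least linearly on the event that they tend to $+\infty$. Apply this to the map induced on $E$, whose return time is integrable. We get $\alpha(\Lambda) > 0$ almost surely on $E$, and we let $j \to \infty$.
\end{proof}

\section{Applications} \label{S:app}

To check Zariski density we use the following facts, due to Furstenberg and Zimmer; see \cite[Section 3.2]{Zi} and \cite{BDL}. Let $W$ be a representation and $\lambda \in \Prob(\Proj(W))$.
\begin{enumerate}
\item[(a)] The $G$-orbit of $\lambda$ is locally closed.
\item[(b)] The stabilizer $G_\lambda$ is Zariski closed in $G$.
\item[(c)] The quotient of $G_\lambda$ by the pointwise stabilizer of $\supp \lambda$ is compact.
\end{enumerate}
Through the Pl\"ucker embedding, they also apply to measures on the set of subspaces of $W$.

\begin{lemma} \label{L:borel}
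A random subspace of a representation, whose law is invariant under a Zariski dense subgroup of $G$, is almost surely $G$-invariant.
\end{lemma}

\begin{proof}
By (b) the law is $G$-invariant. By (c), $G$ acts on its support through a compact quotient. This quotient is trivial, because $G$ is connected and has no compact factors.
\end{proof}

\subsection{Invariant random graphs}

Consider an invariant random graph with finite mean degree. Lift each vertex to an independent uniform point of its fiber in $G$, and give weight $1$ to the edges. We obtain a $G$-invariant random network $\omega$ of finite intensity. Since $G$ is unimodular, its Palm law $\QQ$ satisfies \eqref{E:mtp}. A $G$-invariant property holds almost surely if and only if it holds $\QQ$-almost surely; see \cite{AM} for both facts.

Let $L$ be as in Definition \ref{D:network}. The subspace $xL(x^{-1}\omega)$ does not depend on the vertex $x$, so it is a $G$-equivariant function of the unrooted network. Its law is $G$-invariant, and Lemma \ref{L:borel} shows that $\QQ$ is Zariski dense. Note that $\xi$ does not depend on the lifts, since it is determined by the points $x_n o$.

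\begin{proof}[Proof of Theorem \ref{T:graphs}]
We have $p(e, x_1) = 1/\deg(e)$, and $\PP$ is biased by the degree. So (1) and (2) give the two hypotheses of Theorem \ref{T:main}.

Assume (3), and regard the vertices as points of $X$. Geodesic triangles in $X$ are $\delta_0$-thin for some $\delta_0$. The endpoints of an edge $xy$ lie on the boundary of an open ball $B(w, \rho)$ containing no vertex. A point $z \in [x,y]$ is within $\delta_0$ of $[w,x] \cup [w,y]$, so $d(z,w) \leq \rho - d(z, \{x,y\}) + 2\delta_0$. Therefore
\begin{equation} \label{E:chord}
d(z, \{x,y\}) \leq d(z, V) + 2\delta_0.
\end{equation}

The flat $F$ is a geodesic $\gamma$, which we parametrize by arc length with $\gamma(0) = g_0 o$. Choose $R$ with $\PP(D > R) \leq \epsilon$, and call an integer $i$ \emph{occupied} if $d(\gamma(i), V) \leq R + 1$. Suppose that $D \leq R$ and $D \circ T^n \leq R$. Then $x_n$ is within $R + 1$ of $\gamma(i_n)$ for some occupied $i_n$.

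By convexity of the metric, the part of $\gamma$ between $0$ and $i_n$ is within $R + 1$ of $[x_0, x_n]$. By thinness, $[x_0, x_n]$ is within $\delta_0 \lceil \log_2 n \rceil$ of the union of the segments $[x_{k-1}, x_k]$, $1 \leq k \leq n$. Now \eqref{E:chord} shows that, for each occupied $i$ between $0$ and $i_n$, the point $\gamma(i)$ is within $C \log(n+1)$ of one of $x_0, \dots, x_n$. There are thus at most $C' n \log(n+1)$ such integers, with $C'$ depending only on $R$ and $\delta_0$.

Let $Z_n$ consist of the points $\gamma(i)$, where $i$ runs over the first $C' n \log(n+1)$ occupied integers on each side of $0$, including $0$ if it is occupied. This set is determined by $\omega$, $\xi$ and $\eta$. The sets $A(Z_n)$ of Lemma \ref{L:crowd} have size $O(n \log n)$, and contain $x_n$ with probability at least $1 - 3\epsilon$. We conclude by Proposition \ref{P:criterion}.
\end{proof}

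\begin{proof}[Proof of Theorem \ref{T:PD}]
The Voronoi cells form a locally finite closed cover of $X$, so the Delaunay graph is connected. The degree of $o$ and the length of the longest edge at $o$ have all moments under the Palm law (see \cite{Pa} or the Appendix). Thus Theorem \ref{T:graphs} and Proposition \ref{P:drift} both apply. By Lemma \ref{L:shift} and irreducibility, $\Lambda$ is a function of $\omega$ that does not depend on the root. It is constant because the Poisson process on $G$ is ergodic. Finally, since $\Lambda$ is regular, the endpoint of the ray $\exp(t\Lambda)o$ has stabilizer $P$, and the limit point of the walk corresponds to $g_0 P = \xi$.
\end{proof}

\subsection{Graphs on discrete subgroups}

Let $\Gamma < G$ be discrete and Zariski dense. Consider a $\Gamma$-invariant random connected graph with vertex set $\Gamma$ and finite mean degree. Its law satisfies \eqref{E:mtp}, and it is Zariski dense by Lemma \ref{L:borel}.

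\begin{example} \label{X:long}
Start from a Cayley graph of a finitely generated $\Gamma$. Add each pair $\{x,y\}$ as an edge independently with probability $q(x^{-1}y)$, where $q$ is symmetric and summable. The degree has all moments, so Theorem \ref{T:main} applies however slowly $q$ decays. For suitable $q$, the increment $x_1$ has infinite entropy and infinite logarithmic moment.
\end{example}

\subsection{Percolation clusters}

When there are infinitely many infinite clusters, Lemma \ref{L:borel} does not apply directly. We combine sprinkling with an invariant metric argument of the kind used in \cite{BF}. Two results on Bernoulli percolation on Cayley graphs are needed.
\begin{itemize}
\item If $p_c < p' < p$, then in the monotone coupling every infinite $p$-cluster almost surely contains an infinite $p'$-cluster \cite{HP}.
\item If the edges carry additional independent, identically distributed labels, every $\Gamma$-invariant real Borel function of the labelled configuration and of an infinite cluster is almost surely constant. This follows from ergodicity and from indistinguishability with scenery \cite[Theorem 3.3 and Remark 3.4]{LS}.
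\end{itemize}

\begin{proof}[Proof of Theorem \ref{T:perc}]
Let $p > p_c$ be the parameter, and let $\QQ$ be the law of the cluster of $e$, conditioned to be infinite. It satisfies \eqref{E:mtp} and has bounded degrees, so it remains to prove Zariski density. A subspace $L$ as in Definition \ref{D:network} gives a subspace $L(C)$ for each infinite cluster $C$, with $L(\gamma C) = \gamma L(C)$ for $\gamma \in \Gamma$.

Fix $p' \in (p_c, p)$. Write the configuration as $\beta \cup \zeta$, where $\beta$ is Bernoulli$(p')$ and $\zeta$ is an independent Bernoulli percolation with positive parameter. For an infinite cluster $B$ of $\beta$, let $L(\beta, B, \zeta)$ be the subspace attached to the cluster of $\beta \cup \zeta$ containing $B$. Let $\lambda(\beta, B)$ be its conditional law given $\beta$. We claim that this law is a point mass.

The $G$-orbit of $\lambda(\beta, B)$ is a $\Gamma$-invariant function, with values in a countably separated space by (a). So it is almost surely a fixed orbit $G\lambda_0$. By (c), the group $G_{\lambda_0}$ preserves a metric on $\supp \lambda_0$ which is compatible with the topology. Translating it, we get a Borel equivariant family of metrics $d_\lambda$ on $\supp \lambda$, for $\lambda \in G\lambda_0$. Let $\zeta'$ be an independent copy of $\zeta$. The function
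$$d_{\lambda(\beta, B)}\big( L(\beta, B, \zeta), \, L(\beta, B, \zeta') \big)$$
is $\Gamma$-invariant, hence almost surely constant. Given $\beta$, it is the distance between two independent points with the same law in a separable metric space, so it takes arbitrarily small values with positive probability. The constant is therefore $0$, which proves the claim.

Given $\beta$, any two of its infinite clusters are joined in $\beta \cup \zeta$ with positive probability. Their point masses must then coincide. We have thus obtained a single subspace $L'(\beta)$, depending equivariantly on $\beta$, and it is $G$-invariant by Lemma \ref{L:borel}. Every infinite cluster $C$ of $\beta \cup \zeta$ contains an infinite cluster of $\beta$, so $L(C) = L'(\beta)$.
\end{proof}

\section{Appendix}

\subsection{Proof of Lemma \ref{L:shift}}

We have $m(y) \check p(y,x) = m(x) p(x,y)$. So, once the bias $m(e)$ is included, the weight of a segment $(x_{-k}, \dots, x_l)$ is
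$$m(x_{-k}) \prod_{i=-k}^{l-1} p(x_i, x_{i+1}).$$
This expression does not depend on which vertex of the segment is the root. Moving the root from $x_0$ to $x_1$ by \eqref{E:mtp} shows that $T$ preserves $\PP$. Its inverse moves the root to $x_{-1}$.

Let $f$ be a bounded function of $\omega$ and $x_{-k}, \dots, x_k$. Its conditional expectation on the invariant $\sigma$-algebra is the limit of both its forward and its backward ergodic averages. It is therefore measurable with respect to $\omega$ and the future, and also with respect to $\omega$ and the past. These are independent given $\omega$, so it is a function of $\omega$. Such functions $f$ are dense in $L^1(\PP)$. \qed

\subsection{Existence of harmonic families}

Let $\widehat\QQ$ be the law of $\omega$ under $\PP$. The Borel maps $\nu : \Omega \to \Prob(B)$, taken modulo null sets, form a weak-$*$ compact convex subset of the dual of $L^1(\widehat\QQ; C(B))$. This set is preserved by the affine map
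$$\nu \mapsto \Big( \omega \mapsto \sum_{x \in V} p(e,x) \, x\,\nu(x^{-1}\omega) \Big).$$
By \eqref{E:mtp}, this map is the adjoint of the contraction of $L^1(\widehat\QQ; C(B))$ which sends $\varphi$ to $(\omega, z) \mapsto \sum_x \check p(e,x) \varphi(x^{-1}\omega, x^{-1}z)$. It is thus weak-$*$ continuous. The Markov--Kakutani theorem gives a fixed point, which is a harmonic family. \qed

\subsection{Moments for the Poisson--Delaunay graph}

The Palm law is that of the Poisson process with $o$ added. Let $R$ be the supremum of the lengths of the edges at $o$. If $R > 2k$, there is an empty open ball of radius at least $k$ with $o$ on its boundary. It contains an open ball of radius $k$ centered on the sphere $S(o,k)$. It thus contains an open ball of radius $k - 1$ centered at a point of a fixed maximal $1$-separated subset of that sphere, and this subset has at most $Ce^{Ck}$ points. Balls of radius $k$ in $X$ have volume at least $c k^2$. Hence
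$$\PP_o(R > 2k) \leq C e^{Ck} e^{-c'(k-1)^2},$$
and $R$ has all exponential moments. The degree of $o$ is at most the number of points within distance $R$ of $o$. Summing over the values of $\lceil R \rceil$ and applying the Cauchy--Schwarz inequality shows that it has all moments. \qed

\end{document}
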